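# Multipliers of degenerating rational maps: uniform concentration and the first exploding cycle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Gaussian concentration inequality for the multipliers of the periodic points of a complex rational map, with constants that depend only on the degree. It gives a version of Favre's blow-up theorem for meromorphic families that has the optimal exponent, is uniform in the period and the parameter, and has an exponentially small exceptional set. We also show that if some multiplier blows up, then one of period at most $\log_2 r+O_d(1)$ does, where $r$ is the order of vanishing of the resultant. This bound is sharp in every degree $d\ge4$. In particular, Favre's conjecture that this period is bounded in terms of $d$ alone is false.

## 1. Introduction

Let $f$ be a complex rational map of degree $d\ge 2$. Let $J$ be its Julia set, $\mu$ its measure of maximal entropy, and $L(f)=\int\log|df|\,d\mu$ its Lyapunov exponent. The $d^n+1$ points of $\operatorname{Fix}(f^n)$ are always counted with multiplicity. For such a point $p$, put
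$$\chi(p)=\tfrac1n\log|(f^n)'(p)|.$$
Let $F$ be a homogeneous lift of $f$ whose largest coefficient has modulus $1$, and set
$$H(f)=\max\{1,-\log|\operatorname{Res}F|\},\qquad h(f)=\inf_{\varphi\in \mathrm{PGL}_2(\mathbb C)}H(\varphi^{-1}\circ f\circ\varphi).$$
The quantity $h(f)$ measures how degenerate the conjugacy class of $f$ is.

A *meromorphic family* $(f_t)$ is given by lifts $F_t\neq0$, holomorphic in $|t|<1$, with $\operatorname{Res}F_t\ne0$ for $t\neq0$. It is *degenerating* if the conjugacy class of $f_t$ diverges as $t\to0$. In that case $r=\operatorname{ord}_{t=0}\operatorname{Res}F_t\ge1$.

The family defines a rational map $f_{\rm na}$ over $\mathbb C((t))$, where $|t|=e^{-1}$. Its Lyapunov exponent $\lambda\geq 0$ satisfies
$$L(f_t)/\log|t|^{-1}\longrightarrow\lambda\qquad(t\to0),\tag{1}$$
see [DeM, F2]. Let $N$ be the least period of a cycle whose multiplier blows up at $t=0$. Equivalently, $N$ is the least period of a classical repelling cycle of $f_{\rm na}$.

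### Known results

Favre and Rivera-Letelier [FRL] proved that $N<\infty$ if and only if $\lambda>0$; see also Luo [Lu]. They also proved that if $\lambda=0$, then $\chi(p)$ is bounded above uniformly in $n$ and in $0<|t|\le\frac12$.

For $\lambda>0$, Favre's main theorem [F1, Theorem 1] gives the following. Let $0<\lambda'<\lambda/2$ and $\varepsilon>0$, and let $n$ be large. Then there is $C(\varepsilon,n)>0$ such that, for $0<|t|\le\frac12$, at least $(1-\varepsilon)d^n$ points of $\operatorname{Fix}(f_t^n)$ satisfy
$$\max\{1,|(f_t^n)'(p)|\}^{1/n}\ge C(\varepsilon,n)\,|t|^{-\lambda'}.$$
Favre obtains a constant independent of $n$ only for stable polynomial families such that $f_{\rm na}$ has no recurrent critical point in its Julia set. Gong [G] extended the theorem to degenerating sequences. That version also reaches half the Lyapunov exponent and is not uniform in the period.

The *average* of the exponents of the cycles of period $n$ approximates $L(f)$. This is due to Berteloot, Dupont and Molino [BDM], with error terms by Okuyama [O] and by Gauthier, Okuyama and Vigny [GOV1, GOV2]. For a fixed map, periodic points equidistribute exponentially fast [DDK], and they satisfy a large deviation principle under a non-uniform hyperbolicity assumption [CR].

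As for $N$, one has $N=1$ for quadratic maps (Milnor [M]), $N\le2$ for polynomials (Huguin [H]), and $N\le3$ for cubic maps (Favre [F1]). Favre conjectured in [F1] that $N$ is bounded in terms of $d$ whenever $\lambda>0$.

### New results

**Theorem A.** *For every $d\ge2$ there are $C,c>0$ such that, for every complex rational map $f$ of degree $d$, every $n\ge1$ and every $0<\varepsilon\le1$,*
$$\#\{p\in\operatorname{Fix}(f^n):\ |\chi(p)-L(f)|>\varepsilon\,h(f)\}\le C\,d^n e^{-c\varepsilon^2n}.$$

**Corollary B.** *Let $(f_t)$ be any degenerating family of degree $d$, and let $0<\eta\le r$. There is $K\geq 1$, depending only on the family and on $\eta$, with the following property. For all $n\ge1$ and all $0<|t|\le\frac12$, the inequalities*
$$K^{-1}|t|^{-\lambda+\eta}\le|(f_t^n)'(p)|^{1/n}\le K|t|^{-\lambda-\eta}$$
*hold for all but at most $C d^n\exp(-c\eta^2n/r^2)$ points $p\in\operatorname{Fix}(f_t^n)$. Here $C,c>0$ depend only on $d$.*

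Compared with Favre's theorem:

- The exponent $\lambda/2$ is replaced by $\lambda$, and there is a matching upper bound.
- The constant is independent of $n$, with no hypothesis on the family.
- The exceptional proportion is exponentially small in $n$.

Theorem A also applies directly to sequences. If $L(f_k)/h(f_k)\to\lambda>0$, it gives Gong's conclusion for every exponent below $\lambda$, uniformly in the period. (It is remarked in [G] that the conclusion may fail above half the limiting exponent. With the present normalization it cannot fail below $\lambda$.)

**Theorem C.**

1. *For every degenerating family of degree $d$ with $\lambda>0$,*
$$N\le\log_2r+d\log_2(d+1)+31.$$
2. *For all integers $q>d\ge4$, the family*
$$f_t(z)=\frac{z^2-t^{q-1}z^d}{1-t^qz^d}$$
*has $\lambda>0$, $r=(d-2)q$ and $N\ge\log_2r-2\log_2d$.*

Thus Favre's conjecture fails for every $d\ge4$, and part 1 replaces it by a bound that is optimal up to an additive constant. Section 7 also shows that Theorem A is sharp in two respects: the order $\varepsilon^2$ is optimal for $d\ge3$, and $h(f)$ cannot be replaced by $L(f)$ for $d\geq4$.

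**Method.** The main difficulty in Theorem A is that $\log|df|$ is unbounded. Exponential large deviation bounds can fail for observables with logarithmic singularities [NT]. We control the singularities with uniform versions of two lemmas of Denker, Przytycki and Urbański [DPU]. We then pass from $\mu$ to periodic points by a one-sided potential estimate and convexity. The proof of Theorem C is independent of Theorem A.

## 2. Potentials

In Sections 2–5, all positive constants $C,c,C_i$ depend only on $d$. The unnumbered ones may change from line to line. We conjugate $f$ so that $H:=H(f)\le2h(f)$. It then suffices to prove Theorem A with $H$ in place of $h(f)$. Write $L=L(f)$, and recall that $L>0$. The letter $\gamma$ runs over the $2d-2$ critical points, with multiplicity.

Let $[z,w]=|Z\wedge W|/(\|Z\|\|W\|)\le1$ be the chordal distance, where $Z,W\in\mathbb C^2$ lift $z,w$. Put
$$\ell(z,w)=-H^{-1}\log[z,w]\in[0,\infty].$$

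The function $u(z)=\log\|F(Z)\|-d\log\|Z\|$ satisfies $|u|\le CH$, by the Bézout identities for the resultant. The polynomial $F(Z)\wedge F(W)$ is divisible by $Z\wedge W$, and the quotient has bounded coefficients. Hence
$$[f(z),f(w)]=\beta(z,w)\,[z,w],\qquad\beta(z,z)=|df(z)|,$$
and there is $M=e^{C_0H}$ such that $\beta\le M$, $\beta$ is $M$-Lipschitz in each variable, and $u$ is $M$-Lipschitz. In particular,
$$f\text{ is }2M\rho\text{-Lipschitz on the closed ball of radius }\rho\text{ about a critical point.}\tag{2}$$

Let $g=\sum_{j\ge0}d^{-j-1}u\circ f^j+\text{const}$. Normalize the Laplacian so that $\Delta\log[\cdot,a]=\delta_a-\omega$, where $\omega$ is the spherical probability measure. Then $\mu=\omega+\Delta g$, so $\int\log[z,a]\,d\mu(z)-g(a)$ is independent of $a$. We can therefore choose the constant in $g$, of size $O(H)$, so that the symmetric kernel
$$\Phi(z,a)=\Phi_a(z)=H^{-1}\big(\log[z,a]-g(z)-g(a)\big)$$
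satisfies
$$H\Delta\Phi_a=\delta_a-\mu,\qquad\int\Phi_a\,d\mu=0,\qquad|\Phi+\ell|\le C.$$
Up to the factor $-1/H$, this is the Arakelov–Green function of $f$ (see [BR]). Note that $\Phi\le C$.

Split the series for $g$ after $k$ terms. With $C_1=C_0+\log d$, we get
$$\ell(a,a')\ge C_1k\ \Longrightarrow\ |g(a)-g(a')|\le CHd^{-k}.\tag{3}$$
Let $C_2=C_1+2$. By (3) and the triangle inequality, for $k\ge0$ and $s\ge1$,
$$\ell(a,a')\ge C_2(k+s),\quad\min\{\ell(z,a),\ell(z,a')\}\le s\ \Longrightarrow\ |\Phi_a(z)-\Phi_{a'}(z)|\le Cd^{-k}.\tag{4}$$

Define
$$\Lambda\psi(x)=\frac1d\sum_{f(y)=x}\psi(y),\qquad S_m\psi=\sum_{j=0}^{m-1}\psi\circ f^j,\qquad\phi=\sum_\gamma\Phi_\gamma .$$
We have $\int\Lambda\psi\,d\mu=\int\psi\,d\mu$ and $\Lambda(\psi_1\cdot\psi_2\circ f)=\psi_2\,\Lambda\psi_1$.

**Lemma 1.**

(a) $\Phi(f(z),a)=\sum_{f(b)=a}\Phi(z,b)$. *Consequently* $\Lambda^k\Phi_a=d^{-k}\Phi_{f^k(a)}$.

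(b) $\Phi(f^n(z),z)=\sum_{p\in\operatorname{Fix}(f^n)}\Phi(z,p)$.

(c) $H\phi=\log|df|-L+2g-2g\circ f$.

*Proof.* In each identity the two sides have the same Laplacian, so they differ by a constant. In (a) and (c) both sides have $\mu$-integral zero.

In (b), write $\Phi(f^n(z),z)=\sum_p\Phi(z,p)+\kappa$. Sum over $z\in f^{-n}(a)$, where $a$ is not periodic. By (a) and symmetry,
$$\Phi(f^n(a),a)=\sum_p\Phi(p,a)+d^n\kappa=\Phi(f^n(a),a)+(d^n-1)\kappa .$$
So $\kappa=0$. ∎

For $A\geq0$, let $\mathcal S(A)$ be the set of functions $\psi\not\equiv-\infty$ such that $H\psi+Av$ is subharmonic for every local potential $v$ of $\mu$. This set contains the constants and is stable under maxima. We have $\Phi_a\in\mathcal S(1)$, and $S_m\phi\in\mathcal S(2d^m)$ by Lemma 1(a).

**Lemma 2.** *If $\psi\in\mathcal S(A)$, then*
$$\Lambda^k\psi\le\int\psi\,d\mu+CAd^{-k},\qquad\sum_{p\in\operatorname{Fix}(f^n)}\psi(p)\le(d^n+1)\int\psi\,d\mu+CA.$$

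*Proof.* The measure $\nu=H\Delta\psi+A\mu$ is positive and has mass $A$. The Riesz representation reads $\psi=\int\psi\,d\mu+\int\Phi_b\,d\nu(b)$. Apply Lemma 1(a),(b) and the bound $\Phi\le C$. ∎

**Lemma 3.** *For all $a$ and all $s\ge0$, we have $\mu\{\ell(\cdot,a)\ge s\}\le Ce^{-cs}$.*

*Proof.* Choose an isometric coordinate in which $a=0$. We have
$$\int\log\frac{[z,w]}{[z,0]}\,d\mu(z)=g(w)-g(0).$$
Average this over the circle $|w|=\rho:=e^{-C_1kH}$. By (3),
$$\int\log^+\frac{\rho}{|z|}\,d\mu(z)\le CHd^{-k}+\rho^2\le CHd^{-k}.$$
The integrand is at least $H$ where $\ell(z,0)\ge C_1k+2$. That set therefore has measure at most $Cd^{-k}$. ∎

## 3. Returns near critical points

The next two lemmas are versions of [DPU, Lemmas 2.3 and 3.4]. We give proofs because the constants must not depend on $f$.

**Lemma 4.** *Let $z\in J$ and let $\gamma$ be a critical point. For all $m\ge0$ and $K>0$,*
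$$\sum_{j=0}^m\min\{\ell(f^j(z),\gamma),K\}\le C_3m+K.$$
*Moreover, the sum $\sum_{j=0}^m\ell(f^j(z),\gamma)$, with one largest term omitted, is at most $C_3m$.*

*Proof.* Put $C_3=C_0+3$, $z_j=f^j(z)$ and $k_j=\min\{\ell(z_j,\gamma),K\}$. Since $K$ is arbitrary, both assertions follow from
$$\sum_{i\le l\le j}k_l-\max_{i\le l\le j}k_l\le C_3(j-i)\qquad(0\le i\le j).\tag{5}$$

Suppose that $[i,j]$ is a shortest interval on which (5) fails. Then $j>i$. For $i<l<j$, add the inequalities (5) for $[i,l]$ and $[l,j]$. Since (5) fails on $[i,j]$, the number $k_l$ must be smaller than the maximum on each of these two intervals. Applying this to the largest interior value shows that all interior values are smaller than $\kappa:=\min\{k_i,k_j\}$.

Thus $\kappa+\sum_{i<l'<j}k_{l'}>C_3(j-i)$. By minimality, $\sum_{l\le l'<j}k_{l'}\le C_3(j-l)$ for $i<l\le j$. Replace $k_i$ by $\kappa$ and subtract:
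$$\sum_{i\le l'<l}k_{l'}>C_3(l-i)\qquad(i<l\le j).\tag{6}$$

Let $\rho=e^{-H\kappa}$, and let $B_l$ be the closed ball of radius $4\rho$ about $z_l$. For $i\le l<j$, this ball lies within distance $5e^{-Hk_l}$ of $\gamma$. By (2), $f$ is $10Me^{-Hk_l}$-Lipschitz on $B_l$.

Since $10Me^{-C_3H}\le\frac12$, induction and (6) show that $f^{l-i}$ is $\frac12$-Lipschitz on $B_i$ and maps it into $B_l$, for $i<l\le j$. As $[z_i,z_j]\le2\rho$, the map $f^{j-i}$ is a contraction of $B_i$ into itself. This contradicts $z_i\in J$. ∎

**Lemma 5.** *Let $x\in J$, $a\in\mathbb P^1$, $k\ge0$ and $s\ge1$. There is a point $a'$ with $\ell(a,a')\ge s$ and $\ell(f^k(a'),x)\le C(s+k)$.*

*Proof.* For a nondegenerate continuum $W$, put $\sigma(W)=-H^{-1}\log\operatorname{diam}W\geq0$. We claim that for every $y\in W$,
$$\sigma(f(W))\le C+\min\Big\{d\,\sigma(W),\ \sigma(W)+2\sum_\gamma\ell(y,\gamma)\Big\}.\tag{7}$$

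By Lemma 1(a), $[f(z),f(y)]\ge e^{-CH}\prod_{f(b)=f(y)}[z,b]$. Since $W$ is connected, some $z\in W$ is at distance at least $\operatorname{diam}W/(4d)$ from all the points $b$. This gives the first bound.

For the second bound, choose $z\in W$ with $[z,y]=|df(y)|\operatorname{diam}W/(4M)$. Then $\beta(z,y)\ge|df(y)|/2$, so
$$\operatorname{diam}f(W)\ge|df(y)|^2\operatorname{diam}W/(8M).$$
Lemma 1(c) and $L>0$ give $|df(y)|\ge e^{-CH}\prod_\gamma[y,\gamma]$. This proves (7).

Now let $B=\{\ell(a,\cdot)\ge s\}$, and let $a'\in B$ maximize $\rho=[f^k(a'),x]$. Let $W$ be the component of $f^{-k}(\overline B(x,\rho))$ that contains $B$. Then $\sigma(W)\le s$, and $W$ contains a point $y\in f^{-k}(x)\subset J$.

By Lemma 4, after omitting at most $2d-2$ indices $j<k$, we have $\sum_j\sum_\gamma\ell(f^j(y),\gamma)\le Ck$. Apply (7) to $f^j(W)$, using the first bound at the omitted indices and the second bound at the others. This gives $\sigma(f^k(W))\le d^{2d-2}(s+Ck)$. Since $\operatorname{diam}f^k(W)\le2\rho$, the lemma follows. ∎

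Write $\Phi_a^T=\max\{\Phi_a,-T\}$. The next lemma is close in spirit to the estimates of Hao and Ji [HJ] for a fixed map, which also rely on [DPU].

**Lemma 6.** *For $x\in J$, $a\in\mathbb P^1$, $k\ge0$ and $T\ge1$:*

(a) $-C(k+T)d^{-k}\le\Lambda^k\Phi_a^T(x)\le Ce^{-cT}+Cd^{-k}$.

(b) $\Lambda^k\mathbf 1_{\{\ell(\cdot,a)\ge s\}}(x)\le Ce^{-cs}$ *for* $0\le s\le k$.

*Proof.* (a) By Lemma 3, $\int\Phi_a^T\,d\mu=\int(\Phi_a^T-\Phi_a)\,d\mu\le Ce^{-cT}$. The upper bound then follows from Lemma 2.

By Lemma 5 and (4), there is $a'$ with $|\Phi_a^T-\Phi_{a'}^T|\le Cd^{-k}$ everywhere and $\ell(f^k(a'),x)\le C(k+T)$. Hence
$$\Lambda^k\Phi_a^T(x)\ge\Lambda^k\Phi_{a'}(x)-Cd^{-k}=d^{-k}\big(\Phi(x,f^k(a'))-C\big)\ge-C(k+T)d^{-k}.$$

(b) We may assume that $s$ is large. Choose $a'$ with $\ell(a,a')\ge k$ and $\ell(f^k(a'),x)\le Ck$. If $\ell(z,a)\ge s$, then $\ell(z,a')\ge s-1$. So for $T=s-C$, with a suitable $C$, the indicator function is at most $\Phi_{a'}^T-\Phi_{a'}$. By (a) and Lemma 1(a),
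$$\Lambda^k(\Phi_{a'}^T-\Phi_{a'})(x)\le Ce^{-cT}+Ckd^{-k}\le Ce^{-cs}.\qquad∎$$

## 4. A sub-Gaussian bound for the measure of maximal entropy

**Proposition 7.** *For all $m\ge1$ and all real $\tau$ with $|\tau|\le c$,*
$$\int e^{\tau S_m\phi}\,d\mu\le Ce^{C\tau^2m}.$$

*Proof.* Assume $\tau\ne0$. Let $T$ be the least even integer with $T\geq C_4\log(1/|\tau|)$. We choose $C_4$ so large that the terms below which decay exponentially in $T$ are at most $\tau^2$. We then take $|\tau|$ small, so that $T$ is large and $|\tau|T^4$ is small. Write
$$\phi=\phi^T-R,\qquad\phi^T=\sum_\gamma\Phi_\gamma^T,\qquad R=\sum_\gamma R_\gamma,\qquad R_\gamma=\Phi^T_\gamma-\Phi_\gamma.$$
Then $0\le R_\gamma\le(\ell(\cdot,\gamma)-T/2)^+$.

**The singular part.** Fix $\gamma$. For $\mu$-almost every $z\in J$, all the numbers $k_j=\ell(f^j(z),\gamma)$ are finite. Consider the indices $0\le j<m$ with $k_j\ge T/2$. Select one, say $t$, for which $k_t$ is largest. Discard all indices $j$ with $|j-t|\le\lfloor k_t\rfloor$, including $t$. Repeat with the remaining indices until none is left.

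By Lemma 4 with $K=k_t$, the values $k_j$ discarded when $t$ is selected have sum at most $(2C_3+1)k_t$. List the selected indices as $t_1<t_2<\cdots$, and put $n_i=\lfloor k_{t_i}\rfloor$. Then
$$n_i\ge T/2,\qquad t_{i+1}-t_i>n_i,\qquad S_mR_\gamma(z)\le C_5\sum_in_i.$$

Let $B_n=\{\ell(\cdot,\gamma)\ge n\}$. Fix integers $(t_i,n_i)$ satisfying the first two conditions. If there are at least two indices, then
$$\int\prod_{i}\mathbf 1_{B_{n_i}}\circ f^{t_i}\,d\mu=\int\big(\Lambda^{t_2-t_1}\mathbf 1_{B_{n_1}}\big)\prod_{i\ge2}\mathbf 1_{B_{n_i}}\circ f^{t_i-t_2}\,d\mu .$$
Apply Lemma 6(b) repeatedly, and Lemma 3 to the last factor. This bounds the integral by $\prod_iCe^{-cn_i}$.

Put $\alpha=c/(2C_5)$ and sum over all choices of $(t_i,n_i)$, including the empty one:
$$\int e^{\alpha S_mR_\gamma}\,d\mu\le\Big(1+\sum_{n\ge T/2}Ce^{-cn/2}\Big)^m\le e^{\tau^2m}.$$
If $2|\tau|\le\alpha/(2d-2)$, Hölder's inequality gives
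$$\int e^{2|\tau|S_mR}\,d\mu\le e^{\tau^2m}.\tag{8}$$

**The bounded part.** All estimates in this part are on $J$. We use Gordin's martingale decomposition. Put
$$W=\sum_{k=0}^{T-1}\Lambda^k\phi^T,\qquad\xi=W-(\Lambda W)\circ f.$$
Then $\Lambda\xi=0$ and
$$\phi^T=\xi+(\Lambda W)\circ f-\Lambda W+\Lambda^T\phi^T.$$
By Lemma 6(a), $-CT\le W\le C$ and $|\Lambda^T\phi^T|\le\tau^2$. Hence
$$|S_m\phi^T-S_m\xi|\le CT+m\tau^2.\tag{9}$$

For $k<T$, the function $\Lambda^k\Phi_\gamma^T$ is bounded below both by $d^{-k}\Phi_{f^k(\gamma)}$ and by $-CTd^{-k}$. By the Cauchy–Schwarz inequality,
$$W^2\le C+C\sum_\gamma\sum_{k<T}d^{-k}\min\{\ell(\cdot,f^k(\gamma)),T\}^2.$$
Lemma 6(b) now gives $\Lambda^T(W^2)\le C$. Since $\Lambda(\xi^2)=\Lambda(W^2)-(\Lambda W)^2$, we get $\Lambda^k(\xi^2)\le C$ for $k\ge T$. For every $k$ we have $\Lambda^k(\xi^2)\le CT^2$.

Put $q=T^3$ and $X=S_q\xi$. Because $\Lambda\xi=0$, we have $\Lambda^qX=0$, and the cross terms in $\Lambda^q(X^2)$ vanish. Therefore
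$$\Lambda^q(X^2)=\sum_{k=1}^q\Lambda^k(\xi^2)\le Cq.$$
Also $|2\tau S_j\xi|\le C|\tau|T^4\le1$ for $j\le q$. Using $e^y\le1+y+y^2$ for $|y|\le1$, we obtain $\Lambda^q(e^{2\tau X})\le1+C\tau^2q$.

Apply this to successive blocks of length $q$. The last, incomplete block contributes a factor of at most $e$. Thus $\int e^{2\tau S_m\xi}\,d\mu\le e^{1+C\tau^2m}$. By (9),
$$\int e^{2\tau S_m\phi^T}\,d\mu\le Ce^{C\tau^2m}.$$
The proposition follows from this, (8), and the Cauchy–Schwarz inequality. ∎

## 5. Proofs of Theorem A and Corollary B

Lemma 2 bounds sums over periodic points from above. We need only one bound from below. It is a variant of the estimates in [O, GOV1].

**Lemma 8.** *There is a union of cycles $E\subset\operatorname{Fix}(f^n)$ with $\#E\le(2d-2)n$ such that $G=\operatorname{Fix}(f^n)\setminus E$ satisfies $\sum_{p\in G}\phi(p)\ge-Cn$.*

*Proof.* Let $s=C_0n+2$. By (2), $f^n$ is $\frac12$-Lipschitz on each ball $\{\ell(\cdot,\gamma)\ge s\}$. Such a ball contains at most one fixed point of $f^n$. That point is attracting, hence simple. Let $E$ be the union of the cycles of these points.

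Fix $\gamma$, and choose $b$ with $\ell(\gamma,b)=C_2(n+s)$. We have
$$[\gamma,b]\le[\gamma,f^n(\gamma)]+\tfrac12[\gamma,b]+[f^n(b),b].$$
So some $a\in\{\gamma,b\}$ satisfies $[f^n(a),a]\ge[\gamma,b]/4$, and hence $\Phi(f^n(a),a)\ge-Cn$. By Lemma 1(b) and $\Phi\le C$, we get $\sum_{p\in G}\Phi_a(p)\ge-Cn$.

By (4), $|\Phi_a(p)-\Phi_\gamma(p)|\le Cd^{-n}$ for $p\in G$. Thus $\sum_{p\in G}\Phi_\gamma(p)\ge-Cn$. Now sum over $\gamma$. ∎

*Proof of Theorem A.* We may assume $\varepsilon^2n\ge1$, since otherwise the bound is trivial. Put
$$m=\lceil n/2\rceil,\qquad Y=\tfrac1mS_m\phi,\qquad X(p)=\frac{\chi(p)-L}{H}.$$
Use the inequality $y^+\le e^{\tau my}/(\tau m)$ and Proposition 7, with $\tau$ a small constant multiple of $\varepsilon$. For both signs,
$$\int\big(\pm Y-\tfrac\varepsilon2\big)^+d\mu\le\frac{C}{\varepsilon n}e^{-c\varepsilon^2n}\le C\varepsilon e^{-c\varepsilon^2n}.\tag{10}$$

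By Lemma 1(c), $X(p)$ is the average of $\phi$ over the cycle of $p$. It is therefore also the average of $Y$ over that cycle.

Let $|s|\le1$. The function $\max\{Y,s\}$ belongs to $\mathcal S(2d^m)$ and is at least $-1$ on $E$. Convexity on each cycle, followed by Lemma 2, gives
$$\sum_{G}\max\{X,s\}\le\sum_G\max\{Y,s\}\le(d^n+1)\int\max\{Y,s\}\,d\mu+Cd^m.\tag{11}$$

For $s=\varepsilon/2$, subtract $s\,\#G$ from both sides. For $s=-\varepsilon/2$, use the identity $\max\{y,s\}=y+(s-y)^+$, together with $\int Y\,d\mu=0$ and $\sum_GX=\sum_G\phi\ge-Cn$. In the two cases, (10) and (11) yield
$$\sum_G\big(\pm X-\tfrac\varepsilon2\big)^+\le C\varepsilon d^ne^{-c\varepsilon^2n}+Cd^m.$$
Divide by $\varepsilon/2$ and use $1/\varepsilon\le\sqrt n$. We obtain
$$\#\{p:|X(p)|>\varepsilon\}\le Cd^ne^{-c\varepsilon^2n}+C\sqrt n\,d^{m}+\#E.$$
After decreasing $c$ and increasing $C$, the first term absorbs the other two. ∎

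*Proof of Corollary B.* On $0<|t|\le\frac12$ we have $h(f_t)\le r\log|t|^{-1}+O(1)$. By (1), and since $L(f_t)$ is locally bounded for $t\neq 0$,
$$\big|L(f_t)-\lambda\log|t|^{-1}\big|\le\tfrac\eta2\log|t|^{-1}+O_\eta(1).$$
Apply Theorem A to $f_t$ with $\varepsilon=\eta/(2r)$. ∎

For fixed $n$, the multipliers are convergent Puiseux series in $t$. Letting $t\to0$ in Corollary B therefore gives the non-archimedean statement
$$\#\Big\{p\in\operatorname{Fix}(f_{\rm na}^n):\ \Big|\tfrac1n\log|(f_{\rm na}^n)'(p)|-\lambda\Big|>\eta\Big\}\le Cd^ne^{-c\eta^2n/r^2},\tag{12}$$
where $p$ runs over the classical fixed points.

## 6. The first exploding cycle

In this section and the next, $f=f_{\rm na}$ acts on the Berkovich line $\mathsf P$ over the completed algebraic closure of $\mathbb C((t))$. We write $J$ for its Julia set and $\rho$ for the hyperbolic metric.

A *direction* at a point $y$ of type II or III is a component $D$ of $\mathsf P\setminus\{y\}$. We also call $D$ a *disc*, with boundary $\partial D=y$. The complement of a disc is convex. So a disc that meets the convex hull of a set meets the set itself.

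We use the following standard facts about a nonconstant rational map $g$. See [BR, Be1], and [Bk, §6.3] for (F3). Facts (F2) and (F3) use that the residue characteristic is zero.

**(F1)** The map $g$ is open, and $\sum_{g(y)=w}\deg_yg=\deg g$ for every $w$. It induces a surjection $g_*$ from the directions at $y$ to those at $g(y)$, of degree $\deg_yg$ when counted with multiplicities. At a type II point, $g_*$ is a complex rational map. On a short initial segment of a direction, $g$ multiplies lengths by the multiplicity of that direction.

**(F2)** For a disc $D$, either $g(D)=\mathsf P$ or $g(D)=g_*D$. In the second case $g:D\to g(D)$ is proper. Its degree $m$ is the multiplicity of $D$, it has $m-1$ critical points, and the preimage of a subdisc is a disjoint union of discs. Moreover, by the Newton polygon,
$$\rho(g(y),\partial g(D))\ge\deg_y(g)\,\rho(y,\partial D)\qquad\text{for }y\in D\text{ of type II}.$$

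**(F3)** If a disc contains no critical value, its preimage is a disjoint union of discs, each mapped isomorphically onto it. If an open annulus contains no critical value, its preimage is a disjoint union of open annuli, each mapped onto it. The preimage of its skeleton is then the union of their skeleta.

**(F4)** If $g$ maps a disc isomorphically onto a disc that strictly contains it, then $g$ has a classical repelling fixed point.

**(F5)** (Rivera-Letelier; see [Be1, Theorem 12.5].) If $\deg g\ge2$, then $g$ has a classical repelling fixed point, or a type II fixed point of local degree at least $2$.

Call a disc $D$ *$k$-full* if $f^k(D)\supset J$. Such a disc meets $J$ and is also $(k+1)$-full. The next criterion is proved by an islands argument in the spirit of Ahlfors; compare [Be2].

**Proposition 9.** *If some point $y$ has three $k$-full directions, then $N\le k+6$.*

*Proof.* Let $Y=f^{-6}(y)$. By the Riemann–Hurwitz formula, at least $\deg_{y'}(f^6)+2$ directions at each $y'\in Y$ are sent by $f^6_*$ to the three given directions. This gives at least $d^6+2\#Y$ directions in all.

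Since $\mathsf P$ is a tree, at most $2\#Y-2$ directions at points of $Y$ contain another point of $Y$. The remaining directions are pairwise disjoint, and their images under $f^6$ omit $y$. So for one of the three given directions $U$, there is a family $\mathcal D$ of more than $d^6/3$ disjoint discs, each mapped properly onto $U$ by $f^6$. Each of these discs meets $J$.

Let $n\le k$ be minimal with $f^n(U)\supset J$. Then $n\ge1$, and $V=f^{n-1}(U)$ is a disc. Discard the members of $\mathcal D$ that contain $f(\partial V)$ or a critical value of $f$. There are at most $2d-1$ of them.

Each remaining $D$ meets $J\subset f(V)$. By (F3), some disc $D^1$ that meets $V$ is mapped isomorphically onto $D$ by $f$. Since $\partial V\notin D^1$, we have $D^1\subset V$.

Let $m$ be the degree of $f^{n-1}:U\to V$. If no component of the preimage of $D^1$ in $U$ has degree one, then this preimage contains at least $m/2$ of the $m-1$ critical points. This happens for at most one $D$, which we also discard. For each remaining $D$ we obtain a disc $D'\subset U$ that $f^n$ maps isomorphically onto $D$.

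The discs $D'$ are disjoint, and $f^6$ has at most $12d-12$ critical values. Since $d^6/3>2d+(12d-12)$, some $D'$ contains none of them. The corresponding $D$ then contains a disc $D''$ that $f^6$ maps isomorphically onto $D'$.

Thus $f^{n+6}:D''\to D$ is an isomorphism. We have $D''\ne D$, because $f^{n+6}(D)\supset J$ and $D\not\supset J$. Now apply (F4). ∎

### Proof of Theorem C(1)

Since $\lambda>0$, there is a classical repelling cycle. Its backward orbit shows that $J$ contains infinitely many classical points. We may assume $N>1$. By (F5) there is a type II fixed point $x$ with $\deg_xf\ge2$.

The point $x$ is not totally invariant, since $J\ne\{x\}$. Let $x'\in f^{-1}(x)$ be farthest from $x$, and put $R=\rho(x,x')>0$. Let $o$ be the midpoint of $[x,x']$.

**Step 1: the point $o$ has two $6$-full directions.**

We claim that every disc $U\ni x$ with $\rho(x,\partial U)\ge R/2$ is $5$-full. Suppose not. Then the sets $U_j=f^j(U)$, for $j\le5$, are discs containing $x$. By (F2), $\rho(x,\partial U_j)$ at least doubles at each step.

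For $j=2,3,4$, the disc $U_j$ therefore contains $f^{-1}(x)$, and $f:U_j\to U_{j+1}$ has degree $d$. So the closed disc $\mathsf P\setminus U_j$ contains $d-1$ critical points and is mapped onto $\mathsf P\setminus U_{j+1}$.

There are only $2d-2$ critical points, so two of these three closed discs meet. They both omit $x$, so they are nested, and the later one is strictly smaller. An iterate of $f$ thus maps some $\mathsf P\setminus U_i$ onto a strictly smaller closed subdisc. Hence $\mathsf P\setminus U_i$ lies in the Fatou set and $U_i\supset J$. This contradiction proves the claim.

So the direction at $o$ that contains $x$ is $5$-full. By (F2), the image of the direction that contains $x'$ is either $\mathsf P$ or a disc to which the claim applies. That direction is therefore $6$-full.

**Step 2: an increasing sequence of trees.**

Let $T_j$ be the convex hull of $\bigcup_{i=j}^{j+5}f^{-i}(o)$. By (F2), $f^{-1}(\operatorname{hull}S)\subset\operatorname{hull}f^{-1}(S)$ for every finite set $S$. Hence
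$$T_{j+1}=\operatorname{hull}f^{-1}(T_j).$$

By Step 1, $o$ lies in the convex hull of $J$. Thus both $6$-full directions at $o$ contain points of $f^{-6}(o)$. It follows that $T_0\subset T_1$ and that $T_0$ is not a point. By induction, $T_j\subset T_{j+1}$ for all $j$.

A disc containing $o$ contains one of the two $6$-full directions. So every disc that meets $T_j$ is $(j+11)$-full. By Proposition 9, $N\le j+17$ whenever $T_j$ is not a segment.

Choose three disjoint discs that meet $J$. The preimages of $o$ accumulate on all of $J$, so these discs all meet $T_j$ for large $j$. Such a $T_j$ is not a segment.

If $T_{10}$ is not a segment, then $N\le27$ and we are done. Otherwise let $\kappa\ge10$ be the largest index for which $T_\kappa$ is a segment. Then
$$N\le\kappa+18.\tag{13}$$

Orient $T_\kappa$. For $j\le\kappa$, write $T_j=[a_j,b_j]$ and $I_j=(a_j,b_j)$, and let $|T_j|$ denote the length. Let $\pi:\mathsf P\to T_\kappa$ be the retraction.

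**Step 3: $|T_3|\le44r$.**

The lift $F$ satisfies $\|F(Z)\|\ge e^{-r}\|Z\|^d$, so $f$ is $e^{2r}$-Lipschitz for the chordal metric. Let $x_g$ be the Gauss point. It follows that
$$\rho(x_g,y)\le\rho(x_g,f(y))+2r\qquad\text{for every type II point }y.$$

Let $s=\rho(x_g,x)$, and suppose $s>2r$. After an isometric change of coordinate, $x$ is the boundary of $\{|z|\le e^{-s}\}$. Then $f$ maps $\{|z|<e^{-2r}\}$ into the unit disc, so on this disc $f=\sum c_iz^i$ with $|c_i|\le e^{2ri}$. For $m=\deg_xf\ge2$ we have $|c_m|e^{-ms}=e^{-s}$. Hence $(m-1)s\le 2rm$.

In all cases, therefore, $s\le4r$. So $x'$ and $o$ are within distance $6r$ of $x_g$, and $T_3$ is within distance $22r$ of $x_g$.

**Step 4: the map on the segment.**

Let $y\in f^{-1}(I_{\kappa-1})\subset T_\kappa$. A direction at $y$ whose image meets $T_{\kappa-1}$ must itself meet $T_\kappa$. So each of the two directions at $f(y)$ along the segment has exactly one preimage under $f_*$. These preimages are the two directions at $y$ along $T_\kappa$, and both have multiplicity $\deg_yf$.

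By the Riemann–Hurwitz formula, every other direction at $y$ has multiplicity one. It is mapped isomorphically onto a direction at $f(y)$ that is disjoint from $T_\kappa$. We draw three conclusions.

(i) The set $f^{-1}(I_{\kappa-1})$ is a disjoint union of open intervals $P_1<\dots<P_p$. The map $f:P_i\to I_{\kappa-1}$ is an affine bijection of slope $\pm d_i$, where the $d_i$ are positive integers with sum $d$. Also $p\ge2$, since $|T_\kappa|\ge|T_{\kappa-1}|$.

(ii) If $z$ is classical and $\pi(z)\in\bigcup P_i$, then $\pi(f(z))=f(\pi(z))$.

(iii) A classical point $v$ with $\pi(v)\in I_{\kappa-1}$ has $d$ distinct preimages, so it is not a critical value.

Let $\sigma_-:T_{\kappa-1}\to\overline{P_1}$ and $\sigma_+:T_{\kappa-1}\to\overline{P_p}$ be the two outer inverse branches. Put $d_-=d_1$ and $d_+=d_p$. For $j<\kappa$, the point $a_{j+1}$ is the left end of $\sigma_-(T_j)$, and $b_{j+1}$ is the right end of $\sigma_+(T_j)$.

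Put $E_j^-=(a_j,a_{j-1}]$ and $E_j^+=[b_{j-1},b_j)$. For a sign $s$, let $\theta(s)=s$ if $\sigma_s$ is increasing, and $\theta(s)=-s$ otherwise. Then
$$E_j^s=\sigma_s\big(E_{j-1}^{\theta(s)}\big)\qquad(2\le j\le\kappa).\tag{14}$$

**Step 5: some critical value $v$ satisfies $\pi(v)\in E_\kappa^-\cup E_\kappa^+$.**

Suppose not. By (iii), the annulus $\pi^{-1}(I_\kappa)$ contains no critical value. By (F3), its preimage is a disjoint union of annuli $A_i$, and $T_{\kappa+1}$ is the convex hull of the closures of their skeleta. Each $A_i$ meets $f^{-1}(I_{\kappa-1})\subset T_\kappa$.

Let $y$ be a branch point of $T_{\kappa+1}$. It lies in no $A_i$, because $T_{\kappa+1}\cap A_i$ is the skeleton of $A_i$. So three directions at $y$ each contain some $A_i$. They all meet the segment $T_\kappa$, which is impossible.

**Step 6: the bound on $\kappa$.**

Put $w_i=\pi(f^i(v))$. By (ii) and (14), for $0\le i\le\kappa-1$ we have
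$$w_i=f^i(w_0)\in E_{\kappa-i}^{s_i},\qquad\text{where }s_{i+1}=\theta(s_i).$$
Since $\theta^3=\theta$, we have $s_{i+2}=s_i$ for $i\ge1$. Consequently
$$\rho(w_{i+1},w_{i+3})=d_{s_i}\,\rho(w_i,w_{i+2})\qquad(1\le i\le\kappa-4).\tag{15}$$

The points $w_1,w_3,w_5,w_7$ are in strictly monotone order. So $[w_3,w_5]$ is the intersection of the geodesics $[f(v),f^7(v)]$ and $[f^3(v),f^5(v)]$. Its length is, up to sign, the valuation of a cross-ratio of these four classical points. They are defined over an extension of $\mathbb C((t))$ of degree at most $2d-2$. Therefore
$$\rho(w_3,w_5)\ge\frac1{2d-2}.\tag{16}$$

There are three cases.

*Case 1: $d_{s_1}\ge2$ and $d_{s_2}\ge2$.* By (15), (16) and Step 3,
$$\frac{2^{\kappa-6}}{2d-2}\le\rho(w_{\kappa-3},w_{\kappa-1})\le|T_3|\le44r.$$
So $\kappa\le\log_2r+\log_2d+13$.

*Case 2: $s_1=s_2$ and $d_{s_1}=1$.* Say $s_1=-$, so that $\sigma_-$ is increasing and $w_1<w_2$. The left direction at $w_1$ contains no preimage of $w_2$. It is therefore mapped isomorphically onto the left direction at $w_2$, which strictly contains it. By (F4) we get $N=1$, which was excluded.

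*Case 3: $s_1\ne s_2$, and one of $d_-,d_+$ equals $1$.* Then $|T_{j+1}|\ge(1+1/d)|T_j|$ for $j<\kappa$. Both $\sigma_-$ and $\sigma_+$ are decreasing, so
$$\sigma_-(a_0)\le\sigma_-(a_{\kappa-1})\le\sigma_+(b_{\kappa-1})\le\sigma_+(b_0).$$
The two outer points lie in $T_1$. Hence $\rho(a_{\kappa-1},a_0)+\rho(b_0,b_{\kappa-1})\le d|T_1|$, and $|T_{\kappa-1}|\le(d+1)|T_1|$. It follows that $(1+1/d)^{\kappa-2}\le d+1$, so $\kappa\le2+d\log_2(d+1)$.

Together with (13), these bounds prove Theorem C(1). ∎

## 7. Examples and sharpness

### Proof of Theorem C(2)

The examples are perturbations of tent-shaped Bernoulli maps, in the sense of [FRL]. Write
$$f(z)=z^2\,\frac{1-u}{1-v},\qquad u=t^{q-1}z^{d-2},\qquad v=t^qz^d.$$
A common zero of the numerator and denominator would satisfy $z^2=t^{-1}$ and $z^d=t^{-q}$. This is impossible for complex $0<|t|<1$, because $2q\ne d$. So $(f_t)$ is a meromorphic family of degree $d$.

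From now on, absolute values are non-archimedean. Put
$$s_1=\frac qd,\qquad s_2=\frac{q-1}{d-2}.$$
Since $q>d\ge4$, we have $1<s_1<s_2<2s_1$. The $d$ poles have absolute value $e^{s_1}$, and the $d-2$ nonzero zeros have absolute value $e^{s_2}$. Evaluating the numerator at the poles gives $|\operatorname{Res}F|=e^{-qd}e^{2q}$. Thus $r=(d-2)q$. Moreover,
$$|f(z)|=|z|^2\ \text{ if }|z|<e^{s_1},\qquad|f(z)|\le e\ \text{ if }|z|\ge e^{s_2}.\tag{17}$$

*There is a repelling cycle.* For $s_1<s\le s_2$, the disc $\{|z|<e^s\}$ contains $d$ poles but only two zeros, counted with multiplicity. By (F2) its image is $\mathsf P$. By (17), some iterate of $\{|z|<e\}$ contains such a disc.

Consider the boundary point of $\{|z|<e^{s_2}\}$. Each of the $d-2\ge2$ directions there that contain a nonzero zero of $f$ is mapped onto $\{|z|<e\}$. Together with $\{|z|<e^{s_2}\}$, they give at least three $k$-full directions for some $k$. By Proposition 9, $N<\infty$. Hence the family is degenerating, and $\lambda>0$ by [FRL].

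*Repelling cycles are long.* Take a classical repelling cycle of period $n$. It avoids the critical points $0$ and $\infty$. Its multiplier is therefore the product, over the cycle, of
$$\frac{zf'(z)}{f(z)}=2-(d-2)\frac u{1-u}+d\,\frac v{1-v}.$$
This expression has absolute value at most $1$ unless $|1-u|<1$ or $|1-v|<1$. So one of these two inequalities holds at some point $z$ of the cycle. In the first case $|z|=e^{s_2}$. In the second case $|f(z)|>e^{2s_1}>e^{s_2}$.

In both cases the cycle contains a point of absolute value at least $e^{s_2}$. By (17), the next point has absolute value at most $e$. Within $n-1$ further steps, its orbit must reach $\{|z|\ge e^{s_1}\}$. By (17) this forces $2^{n-1}\ge s_1$. Hence
$$N\ge1+\log_2(q/d)\ge\log_2r-2\log_2d.\qquad∎$$

### The scale $h(f)$ cannot be replaced by $L(f)$

Let $d\ge4$ and let $n$ be arbitrary. Choose a family as above with $N>n$. As $t\to0$, we have $L(f_t)\to\infty$, while $\chi(p)$ stays bounded above on $\operatorname{Fix}(f_t^n)$. So for small $t$, all $d^n+1$ points satisfy $|\chi(p)-L(f_t)|>L(f_t)/2$.

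### The order $\varepsilon^2$ is optimal

For $d\ge3$, let $f(z)=t^{-3}z(z-t)(z^{d-2}-1)$. The preimage of the closed unit disc consists of $d$ disjoint subdiscs, each mapped isomorphically onto it. We have $|f'|=e^2$ on the two subdiscs that contain $0$ and $t$, and $|f'|=e^3$ on the others.

The $d^n$ finite fixed points of $f^n$ correspond to the words of length $n$ in these subdiscs. So $\log|(f^n)'|$ is distributed on them as $3n-B$, where $B$ is binomial with parameters $(n,2/d)$. By (12), $\lambda=3-2/d$.

For small fixed $\eta$ and large $n$, Stirling's formula shows that the left side of (12) is at least $d^ne^{-C\eta^2n}$. Thus the quadratic dependence on the deviation in Theorem A and Corollary B cannot be improved.
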